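\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\ch}{{\rm ch}}
\newcommand{\Td}{{\rm Td}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\cO}{{\mathcal O}}

\begin{document}
\title[Analytic torsion of K\"ahler--Einstein surfaces]
{On the analytic torsion of degenerating K\"ahler--Einstein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a family of projective surfaces with ample canonical bundle degenerate over a disc, and equip each regular fiber with its K\"ahler--Einstein metric. We prove that the logarithm of the analytic torsion of every power of the canonical bundle is a rational multiple of $\log|t|^{2}$, up to an error $O(\log\log|t|^{-2})$. No assumption is made on the singularities of the limit. The coefficient is computed from the double curves and the non-Gorenstein points of the stable limit. This extends to surfaces the leading term of Wolpert's asymptotic formula for hyperbolic curves. For threefolds, we obtain the corresponding result for ratios of torsions. The main step, valid in every dimension, is a $\log\log$ bound for the Donaldson functional of the K\"ahler--Einstein metric.
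\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Consider a smooth projective family of connected $n$-dimensional manifolds with ample canonical bundle over an algebraic curve. Let $T$ be a small disc, with coordinate $t$, centered at a point at infinity of this curve. After a finite base change, the family has a stable model $\pi\colon X\to T$ and a semi-stable model $f\colon Y\to T$ dominating it through a morphism $\mu\colon Y\to X$. We choose $Y$ to be toroidal over $X$ in codimension two (Lemma~\ref{lem:model}).

By Aubin and Yau \cite{Au,Yau}, each regular fiber $Y_{t}=X_{t}$ carries a unique K\"ahler--Einstein form $\omega_{t}\in c_{1}(K_{Y_{t}})$. For $m\in{\mathbf Z}$, let $\tau_{m}(t)$ be the analytic torsion of $K_{Y_{t}}^{m}$ for the metrics induced by $\omega_{t}$. It depends only on the isomorphism class of $Y_{t}$, so the base change is harmless. This article determines the growth of $\tau_{m}(t)$ as $t\to0$ when $n=2$.

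When $n=1$, $\tau_{m}$ is given by special values of the Selberg zeta function and of its derivative. Wolpert's asymptotics \cite{Wo} (see also \cite{BB}) yield
$$
\log\tau_{m}(t)=-\frac{\#\,{\rm Sing}\,Y_{0}}{12}\log|t|^{2}+O(\log\log|t|^{-2}).
$$
In higher dimension, the behavior of analytic torsion is understood for metrics restricted from a smooth total space, by Bismut \cite{Bi}, Yoshikawa \cite{Y07,Y26} and Eriksson--Freixas i Montplet \cite{EF}. It is also understood for the torsion invariants of Ricci-flat manifolds \cite{Y04,FLY,EFM}, where the dependence on the metric can be removed by an explicit factor.

Neither approach applies to $\omega_{t}$. The anomaly formula involves its full curvature tensor, and the metrics may both collapse and bubble. Degenerations of $\omega_{t}$ were studied by Tian \cite{Ti} and Ruan \cite{Ru} in the normal crossing case. For stable families, Song--Sturm--Wang \cite{SSW} treated the Deligne pairing $\langle K,\ldots,K\rangle$, which involves only the first Chern class. To our knowledge, the asymptotic behavior of $\tau_{m}$ for general degenerations has remained open in every dimension $n\geq2$.

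To state the result, set
$$
K=K_{Y/T},\qquad L=\mu^{*}K_{X/T},\qquad A=K-L,\qquad E=T_{Y/T}(-\log Y_{0}).
$$
Here $A$ is an effective $\mu$-exceptional ${\mathbf Q}$-divisor. Let $D={\rm Sing}\,Y_{0}$ be the double locus, with its reduced structure. For $m\geq1$, set
$$
G_{m}=\tfrac12A+\{(m-1)A\},
$$
where $\{\cdot\}$ is the fractional part. When $n=2$ and $G$ is a ${\mathbf Q}$-divisor supported on $Y_{0}$, define
$$
c(G)=\frac{1}{12}\,G\cdot D+\frac16\,G^{3}+\frac1{24}\,G\cdot\bigl(2c_{2}(E)-A^{2}\bigr).
$$

\begin{theorem}\label{thm:A}
Let $n=2$. For every $m\in{\mathbf Z}$, as $t\to0$,
$$
\log\tau_{m}(t)=\kappa_{m}\log|t|^{2}+O(\log\log|t|^{-2}).
$$
The rational numbers $\kappa_{m}$ satisfy $\kappa_{1-m}=-\kappa_{m}$ and
$$
\kappa_{m}=-\frac{2m-1}{24}\,L\cdot D-c(G_{m})\qquad(m\geq1).
$$
\end{theorem}

For $m=0$, this describes the ratio $\tau_{0}=\det\square^{0,2}/\det\square^{0,0}$ of two regularized determinants.

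The number $L\cdot D$ can be read off from the stable model. Along a double curve $\Gamma$ of $X_{0}$, the total space is generically $\{xy=t^{k_{\Gamma}}\}$, and $L\cdot D=\sum_{\Gamma}k_{\Gamma}\,K_{X/T}\cdot\Gamma$.

\begin{corollary}\label{cor:B}
Let $n=2$.
\begin{itemize}
\item[(1)] The sequence $\kappa_{m}+\frac{2m-1}{24}L\cdot D$ $(m\geq1)$ is periodic. In particular, the stable limit $X_{0}$ is normal if and only if the sequence $(\kappa_{m})$ is bounded.
\item[(2)] If $X_{0}$ is Gorenstein, then $\kappa_{m}=-\frac{2m-1}{24}\sum_{\Gamma}k_{\Gamma}\,K_{X/T}\cdot\Gamma$.
\end{itemize}
\end{corollary}

Thus isolated Gorenstein singularities do not contribute. This differs from the case of metrics restricted from the total space, where already an ordinary double point does \cite{Y07,Y26}. A singularity of type $\frac14(1,1)$ with its standard smoothing contributes $(-1)^{m-1}/16$ (Example~\ref{ex:wahl}).

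For threefolds, we determine the growth of all $\tau_{m}$ relative to $\tau_{0}$. We do not determine the growth of $\tau_{0}$ itself.

\begin{theorem}\label{thm:C}
Let $n=3$ and $m\geq1$. Then
$$
\log\frac{\tau_{m}(t)}{\tau_{0}(t)}=\bigl(\kappa(\xi_{m})-\kappa(\xi_{1})\bigr)\log|t|^{2}+O(\log\log|t|^{-2}),
$$
where $\xi_{m}=mK-\lfloor(m-1)A\rfloor$ and $\kappa(\cdot)$ is the intersection number \eqref{eq:kappa}. If $A=0$, the coefficient equals $-\frac{m(m-1)}{24}K^{2}\cdot D$.
\end{theorem}

Both theorems rest on the following estimate. Let $\Delta=2nc_{2}-(n-1)c_{1}^{2}$ be the discriminant of a bundle of rank $n$, and let $\widetilde{\Delta}$ be its Bott--Chern class. Note that $E|_{Y_{t}}=TY_{t}$ for $t\neq0$.

\begin{theorem}\label{thm:D}
Let $n\geq2$, and let $h$ be a smooth Hermitian metric on $E$. Then
$$
\int_{Y_{t}}\widetilde{\Delta}(\omega_{t},h)\wedge\omega_{t}^{n-1}=O(\log\log|t|^{-2}).
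$$
\end{theorem}

The proofs run as follows. The integral in Theorem~\ref{thm:D} is Donaldson's functional \cite{Do}. By its convexity, it is bounded by an expression containing only the curvature of $h$ and the logarithm of the ratio of the two metrics. So no curvature estimate for $\omega_{t}$ is needed. We bound this logarithm by the maximum principle, applied to holomorphic sections of $E\otimes L^{k}$. The bound deteriorates near a subset of codimension two in $X_{0}$, but the loss disappears after integration, because $L^{n-1}$ vanishes on that subset. For surfaces, the Riemann--Roch polynomial involves only $c_{1}^{3}$ and $c_{1}\Delta$. The anomaly formula therefore reduces the Quillen metric to metrics that are smooth on $Y$. For these we use Yoshikawa's results on Quillen metrics and on fiber integrals of Bott--Chern forms \cite{Y07,Y26}.

Section~\ref{s:1} fixes the models and the reference metrics. Section~\ref{s:2} contains the pointwise estimates for $\omega_{t}$, and Section~\ref{s:3} the proof of Theorem~\ref{thm:D}. In Section~\ref{s:4} we compute the singularity of the Quillen metric. In Section~\ref{s:5} we estimate the $L^{2}$-metric and prove the remaining statements.

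\medskip
{\bf Notation.} We put $dd^{c}=\frac{i}{2\pi}\partial\bar\partial$ and $\Lambda=\log|t|^{-2}$. We shrink $T$ whenever convenient. The letters $c,C$ denote positive constants independent of $t$.

For a characteristic polynomial $P$ and two sets of metrics labeled $1$ and $0$, the Bott--Chern class $\widetilde{P}(1,0)$ satisfies $dd^{c}\widetilde{P}(1,0)=P(1)-P(0)$. Thus $\widetilde{c}_{1}(h_{1},h_{0})=-\log(h_{1}/h_{0})$ for a line bundle. We use the transitivity of these classes and the rule $\widetilde{PQ}(1,0)=\widetilde{P}(1,0)\,Q(0)+P(1)\,\widetilde{Q}(1,0)$ \cite[\S1]{GS}.

The analytic torsion is $\tau=\exp(-\sum_{q}(-1)^{q}q\,\zeta_{q}'(0))$, where $\zeta_{q}$ is the zeta function of the Dolbeault Laplacian in degree $q$. The Quillen metric on $\lambda=\bigotimes_{q}(\det H^{q})^{(-1)^{q}}$ is $\|\cdot\|_{Q}^{2}=\tau\,\|\cdot\|_{L^{2}}^{2}$.

\section{Stable and semi-stable models}\label{s:1}

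\subsection{The models}
All spaces and algebraic bundles below are restrictions to $T$ of objects over a projective curve. By \cite{KSB,BCHM,Ko}, after a finite base change the family has a stable model $\pi\colon X\to T$, which commutes with further base change. The variety $X$ has canonical, hence rational, singularities. The fiber $X_{0}$ is reduced and semi-log-canonical, the pair $(X,X_{0})$ is log canonical, and $K_{X/T}$ is ${\mathbf Q}$-Cartier and $\pi$-ample.

\begin{lemma}\label{lem:model}
After a further base change, there are a manifold $Y$, a projective morphism $\mu\colon Y\to X$ which is an isomorphism over $T\setminus\{0\}$, and a closed subvariety $\Sigma\subset X_{0}$ of dimension $\leq n-2$, with the following properties.
\begin{itemize}
\item[(a)] $Y_{0}=\sum_{i}D_{i}$ is a reduced simple normal crossing divisor.
\item[(b)] $L-B$ is $f$-ample for some ${\mathbf Q}$-divisor $B$ supported on $Y_{0}$.
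\item[(c)] Outside $\Sigma$, the map $\pi$ is locally either smooth or given by $xy=t^{k}$ times a smooth factor, and $\mu$ is toroidal.
\end{itemize}
\end{lemma}

\begin{proof}
In codimension one, $X_{0}$ has only double normal crossings. Since the other fibers are smooth, $\pi$ has the stated local form outside a subvariety $\Sigma$ of dimension $\leq n-2$.

Blowing up successively the closures of the singular strata gives a toroidal log resolution of $(X,X_{0})$ over $X\setminus\Sigma$. By Hironaka's theorem it can be completed to a log resolution without any change over $X\setminus\Sigma$. The theorem of \cite[Chap.~II]{KKMS} then makes the special fiber reduced by a base change and a toroidal blowing-up. This gives (a) and (c).

Apart from the base change and normalization, each step blows up an ideal cosupported on the special fiber. Hence there is a $\mu$-ample divisor supported on $Y_{0}$, which gives (b).
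\end{proof}

Since $(X,X_{0})$ is log canonical and $Y_{0}=\mu^{*}X_{0}$ is reduced, $A$ is effective. On $\{xy=t^{k}\}$, the relative tangent sheaf $T_{X/T}$ is freely generated by $x\partial_{x}-y\partial_{y}$ and the coordinate fields of the smooth factor. These lift to a frame of $E$ on any toroidal modification. As $\det E=K^{-1}$, we get
\begin{equation}\label{eq:toroidal}
E=\mu^{*}T_{X/T}\ \text{ on }Y\setminus\mu^{-1}(\Sigma),\qquad {\rm Supp}\,A\subset\mu^{-1}(\Sigma).
\end{equation}
The only toroidal resolution of $\{xy=t^{k}\}$ with reduced special fiber is the minimal one, and its special fiber has $k$ nodes. This proves the formula for $L\cdot D$ given in the Introduction.

\subsection{Reference metrics}
Choose $\ell$ such that $\ell K_{X/T}$ is Cartier and very ample. Let $h_{L}$ be the metric on $L$ obtained from the $\ell$-th root of a Fubini--Study metric, and let $\omega_{L}=c_{1}(L,h_{L})\geq0$. On $Y_{t}$, $t\neq0$, the metric $h_{L}$ is the inverse of a volume form $\Omega$.

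Fix a K\"ahler form $\omega_{Y}$ on a projective compactification of $Y$. Fix Hermitian metrics on the bundles $\cO(D_{i})$, and let $\rho_{i}=\log|s_{i}|^{2}\leq0$, where $s_{i}$ is the canonical section. Since $\sum\rho_{i}=\log|t|^{2}+O(1)$, we have $|\rho_{i}|\leq C\Lambda$ on $Y_{t}$. The form
$$
\eta=\omega_{Y}+\sum_{i}d\rho_{i}\wedge d^{c}\rho_{i}
$$
defines a smooth Hermitian metric on $T_{Y}(-\log Y_{0})$, hence on $E$. Since $L=K-A$, on $Y_{t}$ we have
\begin{equation}\label{eq:Omega}
c\,|s_{A}|^{2}\eta^{n}\leq\Omega\leq C|s_{A}|^{2}\eta^{n}.
\end{equation}

We also have
\begin{equation}\label{eq:FS}
\omega_{L}^{n}\leq C\,\Omega .
\end{equation}
Indeed, let $z_{1},z_{2},\ldots$ be affine coordinates of the projective embedding of $X$. Locally, $\omega_{L}^{n}$ is bounded by a sum of terms $|dz_{a_{1}}\wedge\cdots\wedge dz_{a_{n}}|^{2}$. Each of these relative $n$-forms is a section of $K_{X/T}$ on the regular locus of $X$. By normality, its $\ell$-th power extends to a section of the line bundle $\ell K_{X/T}$, so its $h_{L}$-norm is bounded.

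Finally, choose $k\in\ell{\mathbf Z}_{>0}$ large. By \eqref{eq:toroidal} and the ampleness of $K_{X/T}$, there are sections
\begin{equation}\label{eq:sections}
v_{1},\ldots,v_{p}\in H^{0}(Y,E\otimes L^{k})
\end{equation}
which generate $E\otimes L^{k}$ outside $\mu^{-1}(\Sigma)$. There is also a section $w$ of $kK_{X/T}$ which vanishes on $\Sigma$, but not identically on any $\mu(D_{i})$ of dimension $\geq n-1$. We view $w$ as a section of $L^{k}$ and normalize it so that
$$
\psi:=\log|w|_{h_{L}}^{2}\leq0 .
$$

\section{K\"ahler--Einstein metrics under degenerations}\label{s:2}

In this section all forms are restricted to $Y_{t}$, $t\neq0$, and we write $\omega=\omega_{t}$. The K\"ahler--Einstein equation reads
\begin{equation}\label{eq:MA}
\omega=\omega_{L}+dd^{c}\varphi,\qquad\omega^{n}=e^{\varphi}\,\Omega .
\end{equation}
Up to a constant factor, the metric induced by $\omega$ on $K_{Y_{t}}$ is $h_{L}e^{-\varphi}$.

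\subsection{The potential}

\begin{lemma}\label{lem:barrier}
There are smooth functions $\chi$ on $Y_{t}$ with $|\chi|\leq C$ and
$$
\tfrac12\omega_{L}+dd^{c}\chi\geq c\,\Lambda^{-2}\eta .
$$
\end{lemma}

\begin{proof}
Write $B=\sum b_{i}D_{i}$. By Lemma~\ref{lem:model}(b), there is $\rho'\in C^{\infty}(Y)$ such that $\rho=\sum b_{i}\rho_{i}+\rho'$ satisfies $\omega_{L}+dd^{c}\rho\geq c_{1}\omega_{Y}$ on $Y_{t}$, for some $c_{1}>0$. Set
$$
\chi=\Lambda^{-1}\rho+\epsilon\Lambda^{-2}\sum_{i}\rho_{i}^{2}.
$$
This function is uniformly bounded. On $Y_{t}$, the form $dd^{c}\rho_{i}$ is the restriction of a smooth form on $Y$, and $|\rho_{i}|\leq C\Lambda$. Hence, for $\Lambda\geq2$,
$$
\tfrac12\omega_{L}+dd^{c}\chi\geq(c_{1}-C\epsilon)\Lambda^{-1}\omega_{Y}+2\epsilon\Lambda^{-2}\sum_{i}d\rho_{i}\wedge d^{c}\rho_{i}.
$$
It suffices to fix $\epsilon>0$ with $C\epsilon<c_{1}$.
\end{proof}

Bounds of the following type are known \cite{DGG,PS}, and barriers built from the $\rho_{i}$ go back to \cite{Ti}. We include the short proof.

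\begin{proposition}\label{prop:C0}
We have $-2n\log\Lambda-C\leq\varphi\leq C$.
\end{proposition}

\begin{proof}
At a maximum of $\varphi$ we have $\omega\leq\omega_{L}$. So $e^{\varphi}\leq C$ there, by \eqref{eq:FS} and \eqref{eq:MA}. At a minimum of $\varphi-\chi$ we have $\omega\geq\omega_{L}+dd^{c}\chi\geq c\Lambda^{-2}\eta$. So $e^{\varphi}\geq c\Lambda^{-2n}$ there, by \eqref{eq:Omega} and \eqref{eq:MA}. Since $\chi$ is bounded, the result follows.
\end{proof}

\subsection{Comparison with the logarithmic metric}
Let $S$ be the $\eta$-self-adjoint endomorphism of $TY_{t}$ such that $\omega=\eta(e^{S}\cdot,\cdot)$ as Hermitian metrics.

\begin{proposition}\label{prop:C2}
On $Y_{t}$ we have $|S|_{\eta}\leq C(\log\Lambda-\psi)$.
\end{proposition}

\begin{proof}
{\em (Step 1)} Let $v$ be one of the sections \eqref{eq:sections}, and let $|v|$ be its norm for the metrics $\omega$ and $h_{L}$. We claim that
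\begin{equation}\label{eq:v}
\log|v|^{2}\leq C\log\Lambda\quad\text{on }Y_{t}.
\end{equation}
The mean curvature of $(TY_{t},\omega)$ is $-{\rm Id}$. Where $v\neq0$, the Bochner inequality therefore gives
$$
\tr_{\omega}dd^{c}\log|v|^{2}\geq1-k\,\tr_{\omega}\omega_{L}.
$$
Put $u=\log|v|^{2}-2k(\varphi-\chi)$. By \eqref{eq:MA} and Lemma~\ref{lem:barrier},
$$
\tr_{\omega}dd^{c}u\geq1-2kn+2k\,\tr_{\omega}\bigl(\tfrac12\omega_{L}+dd^{c}\chi\bigr)\geq-C+c\Lambda^{-2}\,\tr_{\omega}\eta .
$$
At a maximum of $u$ we thus have $\tr_{\omega}\eta\leq C\Lambda^{2}$. By \eqref{eq:Omega} and Proposition~\ref{prop:C0}, $\omega^{n}\leq C\eta^{n}$. So, at that point,
$$
\tr_{\eta}\omega\leq(\tr_{\omega}\eta)^{n-1}\,\frac{\omega^{n}}{\eta^{n}}\leq C\Lambda^{2n-2}.
$$
The norm of $v$ for $\eta$ and $h_{L}$ is bounded on $Y$. Hence $|v|^{2}\leq C\Lambda^{2n-2}$ at the maximum of $u$. Since $|\varphi-\chi|\leq C\log\Lambda$, this proves \eqref{eq:v}.

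{\em (Step 2)} The cokernel of $(v_{1},\ldots,v_{p})\colon\cO_{Y}^{p}\to E\otimes L^{k}$ is supported on $\{w=0\}$. By the Nullstellensatz, it is killed near $Y_{0}$ by a power of $w$. So \eqref{eq:v} gives
$$
\omega\leq C\Lambda^{a}e^{-a\psi}\eta
$$
for some $a>0$. This is the required upper bound for the eigenvalues of $S$.

By \eqref{eq:toroidal}, $w$ vanishes on ${\rm Supp}\,A$. So \eqref{eq:Omega} and Proposition~\ref{prop:C0} give
$$
\tr\,S=\log(\omega^{n}/\eta^{n})\geq-C(\log\Lambda-\psi).
$$
Together with the upper bound, this bounds the eigenvalues of $S$ from below.
\end{proof}

\section{Bott--Chern forms under degenerations}\label{s:3}

\subsection{Fiber integrals}
We recall two results of Yoshikawa. Let $M$ be a complex manifold of dimension $n+1$ with a proper surjective holomorphic map to $T$. Let $\gamma$ be a $\partial$- and $\bar\partial$-closed smooth form on $M$ of the appropriate degree.

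First, let $s\neq0$ be a holomorphic section of a Hermitian line bundle, and let $V$ be the part of its divisor supported on $M_{0}$. By \cite[\S4]{Y07},
\begin{equation}\label{eq:log}
\int_{M_{t}}\log|s|^{2}\,\gamma=\Bigl(\int_{V}\gamma\Bigr)\log|t|^{2}+O(1).
\end{equation}

Second, let $F\to F'$ be a homomorphism of Hermitian holomorphic bundles of equal rank, degenerate exactly along a hypersurface $Z\subset M_{0}$. By \cite[\S\S6.3--6.4]{Y26}, $\widetilde{P}(F,F')$ extends to a current on $M$ with
$$
dd^{c}\widetilde{P}(F,F')=P(F)-P(F')-R .
$$
Here $R$ is supported on $Z$. It is the direct image of a characteristic form restricted to a compact divisor in a modification of $M\times{\mathbf P}^{1}$. Moreover,
\begin{equation}\label{eq:deg}
\int_{M_{t}}\widetilde{P}(F,F')\wedge\gamma=-\langle R,\gamma\rangle\log|t|^{2}+O(1).
\end{equation}

Now consider the complex
\begin{equation}\label{eq:seq}
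0\longrightarrow E\longrightarrow TY\xrightarrow{\ df\ }\cO_{Y}\longrightarrow0,
\end{equation}
which is exact outside $D$. Equip its terms with $\eta$, $\omega_{Y}$ and the trivial metric. Let $\Xi=\widetilde{\ch}_{2}(E\oplus\cO,TY)$ be the associated Bott--Chern class on $Y\setminus D$.

\begin{lemma}\label{lem:D}
For every closed smooth $(n-1,n-1)$-form $\gamma$ on $Y$,
$$
\int_{Y_{t}}\Xi\wedge\gamma=-\Bigl(\int_{D}\gamma\Bigr)\log|t|^{2}+O(1).
$$
\end{lemma}

\begin{proof}
Let $q\colon M\to Y$ be a principalization of the Jacobian ideal of $f$ which is the blowing-up of $D$ over the general points of $D$. Then $q^{*}df$ maps $q^{*}TY$ onto a line bundle $\cO(-Z)$, with kernel a vector bundle $U$. Give $U$ and $\cO(-Z)$ the metrics induced by $\omega_{Y}$. Up to a form that is smooth on $M$,
$$
q^{*}\Xi=\widetilde{\ch}_{2}(q^{*}E,U)-\tfrac12\log\|df\|^{2}\,c_{1}(\cO(-Z)).
$$
Apply \eqref{eq:deg} to the first term and \eqref{eq:log} to the second. The fiber integral is then $-\langle R,\gamma\rangle\log|t|^{2}+O(1)$, where $R$ is a closed current of order zero and bidimension $(n-1,n-1)$ supported on $D$. By the support theorem, $R=\sum a_{\Gamma}[\Gamma]$, where $\Gamma$ runs over the components of $D$.

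The coefficient $a_{\Gamma}$ is a characteristic number of the fiber over a general point of $\Gamma$. So it may be computed in the model $f=xy$ with flat metrics. Put $r^{2}=|x|^{2}+|y|^{2}$. The section $x\partial_{x}-y\partial_{y}$ has squared norm $1$ in $E$ and $r^{2}$ in $U$, and $\|df\|^{2}=r^{2}$. Each of the two terms above is thus represented by $-\frac12\log r^{2}\,dd^{c}\log r^{2}$. The form $dd^{c}\log r^{2}$ extends smoothly to the blowing-up and has degree one on the exceptional line. Hence $a_{\Gamma}=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}
Let $h'$ be another smooth metric on $E$. Then $\widetilde{\Delta}(h,h')$ is smooth on $Y$, so its integral against $\omega^{n-1}$ is bounded by $C\int_{Y_{t}}\omega_{Y}\wedge\omega^{n-1}$, which is a constant. We may therefore assume $h=\eta$.

{\em (Step 1)} We recall Donaldson's convexity argument \cite{Do}. Let $h_{u}=\eta(e^{uS}\cdot,\cdot)$ for $0\leq u\leq1$. Let $\Theta_{u}$ be $\frac{i}{2\pi}$ times its curvature, and let $S^{\circ}$ be the trace-free part of $S$. Since $\Delta=c_{1}^{2}-2n\,\ch_{2}$,
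$$
\int_{Y_{t}}\widetilde{\Delta}(\omega,\eta)\wedge\omega^{n-1}=2n\int_{0}^{1}g(u)\,du,\qquad
g(u):=\int_{Y_{t}}\tr(S^{\circ}\Theta_{u})\wedge\omega^{n-1}.
$$
We have $\frac{d}{du}\Theta_{u}=\frac{i}{2\pi}\bar\partial\partial_{h_{u}}S$, and $S$ is $h_{u}$-self-adjoint. Integration by parts gives
$$
g'(u)=\frac{i}{2\pi}\int_{Y_{t}}\tr\bigl(\partial_{h_{u}}S^{\circ}\wedge\bar\partial S^{\circ}\bigr)\wedge\omega^{n-1}\geq0 .
$$
Moreover $g(1)=0$, because $\Theta_{1}\wedge\omega^{n-1}$ is scalar. Hence $g(0)\leq\int_{0}^{1}g\,du\leq0$.

The form $\Theta_{0}$ is the restriction of a smooth ${\rm End}(E)$-valued form on $Y$. By Proposition~\ref{prop:C2},
$$
|g(0)|\leq C\int_{Y_{t}}|S|_{\eta}\,\omega_{Y}\wedge\omega^{n-1}\leq C\log\Lambda+C\,I,\qquad
I:=\int_{Y_{t}}(-\psi)\,\omega_{Y}\wedge\omega^{n-1}.
$$

{\em (Step 2)} It remains to prove $I=O(\log\Lambda)$. Write
$$
\omega^{n-1}=\omega_{L}^{n-1}+dd^{c}\varphi\wedge\Phi,\qquad\Phi=\sum_{j=0}^{n-2}\omega^{j}\wedge\omega_{L}^{n-2-j}\geq0 .
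$$
The Poincar\'e--Lelong formula gives
$$
I=-\int_{Y_{t}}\psi\,\omega_{Y}\wedge\omega_{L}^{n-1}-\int_{Y_{t}}\varphi\,\bigl([{\rm div}\,w]-k\omega_{L}\bigr)\wedge\omega_{Y}\wedge\Phi .
$$
The positive measures $[{\rm div}\,w]\wedge\omega_{Y}\wedge\Phi$ and $\omega_{L}\wedge\omega_{Y}\wedge\Phi$ have masses determined by cohomology, hence independent of $t$. So the second integral is $O(\log\Lambda)$ by Proposition~\ref{prop:C0}.

If $w$ vanishes on $D_{i}$, then $\dim\mu(D_{i})\leq n-2$ by the choice of $w$. Thus $\omega_{L}^{n-1}|_{D_{i}}=0$. By \eqref{eq:log}, the first integral is $O(1)$. This proves the theorem. \qed

\section{The singularity of the Quillen metric}\label{s:4}

From now on $n\in\{2,3\}$. Let $m\in{\mathbf Z}$, and let $\xi=mK+V$, where $V$ is an integral divisor supported on $Y_{0}$. Then $\xi|_{Y_{t}}=K_{Y_{t}}^{m}$ for $t\neq0$. Put
$$
\nu=m-\tfrac12,\qquad N=\xi-\tfrac12K=\nu L+G .
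$$
This defines a ${\mathbf Q}$-divisor $G$ supported on $Y_{0}$. Set
$$
\Pi(N,K,\Delta)=\frac{N^{n+1}}{(n+1)!}+\frac{N^{n-1}(\Delta-K^{2})}{24\,n!}
$$
and define
\begin{equation}\label{eq:kappa}
\kappa(\xi)=-\frac{N^{n-1}\cdot D}{12\,(n-1)!}-\Bigl[\Pi\bigl(N,K,\Delta(E)\bigr)-\Pi\bigl(\nu L,L,\Delta(E)\bigr)\Bigr].
\end{equation}
After substituting $N=\nu L+G$ and $K=L+A$, each term in the bracket has a factor $G$ or $A$. So the bracket is a well-defined rational intersection number.

\begin{theorem}\label{thm:Q}
Let $\sigma$ be a nowhere vanishing holomorphic section of $\det Rf_{*}\xi$ on $T$. For the Quillen metric defined by $\omega_{t}$,
$$
\log\|\sigma(t)\|_{Q}^{2}=\kappa(\xi)\log|t|^{2}+b(t)+O(\log\Lambda).
$$
Here $b=0$ if $n=2$. If $n=3$, the function $b$ is independent of $m$ and $\xi$.
\end{theorem}

\begin{proof}
{\em (Step 1)} Fix a smooth metric on $\xi$. Let $\|\cdot\|_{Q,Y}$ be the Quillen metric defined by it and by $\omega_{Y}|_{Y_{t}}$. The immersion formula of Bismut--Lebeau \cite{BL}, applied to $Y_{t}\subset Y$ as in \cite[\S5]{Bi} and \cite[\S5]{Y07}, gives
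$$
\log\|\sigma(t)\|_{Q,Y}^{2}=-\int_{Y_{t}}\widetilde{\Td}(TY_{t}\oplus\cO,TY)\,\ch(\xi)+O(1).
$$
The Bott--Chern class is that of \eqref{eq:seq}, with the trivial metric on $\cO$ and with $\omega_{Y}$ on the other two terms. See \cite[\S3.3]{Y26} for this form of the statement. By the anomaly formula \cite{BGS}, a change from K\"ahler data $0$ to K\"ahler data $1$ adds $-\int_{Y_{t}}\widetilde{\Td\,\ch}(1,0)$ to $\log\|\sigma\|_{Q}^{2}$.

Label the following data on $Y_{t}$:
\begin{itemize}
\item[$(0)$] the bundle $(TY,\omega_{Y})$, with the fixed metric on $\xi$;
\item[$(1)$] the bundle $(E,\eta)\oplus\cO$, with the fixed metric on $\xi$;
\item[$(3)$] the bundle $(TY_{t},\omega_{t})\oplus\cO$, with the metric on $\xi$ induced by $\omega_{t}$.
\end{itemize}
By transitivity,
$$
\log\|\sigma(t)\|_{Q}^{2}=-\int_{Y_{t}}\widetilde{\Td\,\ch}(3,0)+O(1).
$$

We have $\Td\cdot\ch(\xi)=e^{N}\widehat{A}$, where $N=c_{1}(\xi)+\frac12c_{1}$, and $\widehat{A}=1-\frac1{12}\ch_{2}$ up to terms of complex degree $\geq4$. The component of degree $n+1$ is therefore
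$$
P=\frac{N^{n+1}}{(n+1)!}-\frac{N^{n-1}\,\ch_{2}}{12\,(n-1)!}
$$
if $n=2$. If $n=3$, it is $P$ plus the degree four component of $\widehat{A}$. That component does not involve $\xi$, and its contribution is the function $b(t)$. It remains to compute $\int_{Y_{t}}\widetilde{P}(3,0)$.

{\em (Step 2)} The isomorphism $\det E\cong\det TY$ defined by \eqref{eq:seq} extends to all of $Y$. So the metrics on $N$ in $(0)$ and $(1)$ differ by a smooth function on $Y$. By the product rule and Lemma~\ref{lem:D},
\begin{equation}\label{eq:step2}
-\int_{Y_{t}}\widetilde{P}(1,0)=-\frac{N^{n-1}\cdot D}{12\,(n-1)!}\log|t|^{2}+O(1).
\end{equation}

{\em (Step 3)} For a bundle of rank $n$ with $c_{1}=-K$, we have $\ch_{2}=(K^{2}-\Delta)/2n$. Hence $P=\Pi(N,K,\Delta)$ for the data $(1)$ and $(3)$. We regard $\Pi$ as a polynomial in the classes of three separate bundles, and introduce the intermediate data
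\begin{itemize}
\item[$(2)$] the metric $h_{L}^{\nu}$ on $N|_{Y_{t}}$, the metric $h_{L}$ on $K_{Y_{t}}$, and the form $\Delta(E,\eta)$.
\end{itemize}
For suitable smooth metrics on $G$ and $A$, we have $\widetilde{N}(1,2)=-\log|s_{G}|^{2}$ and $\widetilde{K}(1,2)=-\log|s_{A}|^{2}$. All characteristic forms of $(1)$ and $(2)$ are smooth and closed on $Y$. So the product rule and \eqref{eq:log} give
\begin{equation}\label{eq:step3}
-\int_{Y_{t}}\widetilde{P}(2,1)=-\Bigl[\Pi\bigl(N,K,\Delta(E)\bigr)-\Pi\bigl(\nu L,L,\Delta(E)\bigr)\Bigr]\log|t|^{2}+O(1).
\end{equation}

{\em (Step 4)} In both $(2)$ and $(3)$ we have $N=\nu K$ as Hermitian ${\mathbf Q}$-line bundles. So $P$ is a constant linear combination of $K^{n+1}$ and $K^{n-1}\Delta$. Up to additive constants,
\begin{align*}
\int_{Y_{t}}\widetilde{K^{n+1}}(3,2)&=\sum_{j=0}^{n}\int_{Y_{t}}\varphi\,\omega^{j}\wedge\omega_{L}^{n-j},\\
\int_{Y_{t}}\widetilde{K^{n-1}\Delta}(3,2)&=\int_{Y_{t}}\varphi\,\Phi\wedge\Delta(E,\eta)+\int_{Y_{t}}\widetilde{\Delta}(\omega,\eta)\wedge\omega^{n-1},
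\end{align*}
with $\Phi$ as in Section~\ref{s:3}. Since $|\Phi\wedge\Delta(E,\eta)|\leq C\,\Phi\wedge\omega_{Y}^{2}$, the integrals containing $\varphi$ are taken against measures of bounded mass. They are $O(\log\Lambda)$ by Proposition~\ref{prop:C0}. The last integral is $O(\log\Lambda)$ by Theorem~\ref{thm:D}. Adding \eqref{eq:step2} and \eqref{eq:step3} completes the proof.
\end{proof}

\section{The singularity of analytic torsion}\label{s:5}

\subsection{The $L^{2}$-metric}
For $m\geq1$, recall that
$$
\xi_{m}=mK-\lfloor(m-1)A\rfloor=K+\lceil(m-1)L\rceil .
$$
The divisor $G$ attached to $\xi_{m}$ in Section~\ref{s:4} is $G_{m}$.

\begin{proposition}\label{prop:L2}
Let $m\geq1$, and let $\sigma$ generate $\det Rf_{*}\xi_{m}$ on $T$. Then $\log\|\sigma(t)\|_{L^{2}}^{2}=O(\log\Lambda)$.
\end{proposition}

\begin{proof}
Suppose $m=1$. The $L^{2}$-metric on $H^{q}(Y_{t},K_{Y_{t}})$ is the Hodge metric for the polarization $c_{1}(K_{Y_{t}})$. Since $f$ is semi-stable, the monodromy is unipotent and $R^{q}f_{*}K$ is the canonical extension of this Hodge bundle \cite{St}. By Schmid's estimates \cite{Sc}, the norm of a generator of its determinant lies between two powers of $\Lambda$.

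Suppose $m\geq2$. By the Kawamata--Viehweg vanishing theorem, $R^{q}f_{*}\xi_{m}=0$ for $q>0$. Since $\xi_{m}\geq mL$ and $\xi_{m}-mL$ is $\mu$-exceptional, $f_{*}\xi_{m}=\pi_{*}\cO_{X}(mK_{X/T})$. Let $e_{1},\ldots,e_{d}$ be a basis of this free $\cO_{T}$-module. For a unit vector $(a_{j})\in{\mathbf C}^{d}$, put $e=\sum a_{j}e_{j}$. Up to a constant factor,
$$
\|e\|_{L^{2},Y_{t}}^{2}=\int_{Y_{t}}|e|_{h_{L}}^{2}e^{-m\varphi}\,\omega^{n}=\int_{Y_{t}}|e|_{h_{L}}^{2}e^{(1-m)\varphi}\,\Omega .
$$
The function $|e|_{h_{L}}$ is bounded, because the $\ell$-th power of $e$ is a section of a line bundle on $X$. By Proposition~\ref{prop:C0}, the first expression is at most $C\Lambda^{2nm}$.

For the lower bound, fix a small ball around a smooth point of each component of $X_{0}$. As $e$ is not divisible by $t$ and $X_{0}$ is reduced, $e$ does not vanish identically on $X_{0}$ in at least one of these balls. By continuity and the compactness of the unit sphere of ${\mathbf C}^{d}$, the integral of $|e|_{h_{L}}^{2}\Omega$ over the part of $X_{t}$ in these balls is at least $c$. Since $\varphi\leq C$, the second expression is at least $c$.

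So all eigenvalues of the Gram matrix of $(e_{j})$ lie between $c$ and $C\Lambda^{2nm}$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:A} and \ref{thm:C}}
By Theorem~\ref{thm:Q} and Proposition~\ref{prop:L2},
\begin{equation}\label{eq:final}
\log\tau_{m}(t)=\kappa(\xi_{m})\log|t|^{2}+b(t)+O(\log\Lambda)\qquad(m\geq1).
\end{equation}
Serre duality, realized by the Hodge star operator, gives
$$
\log\tau_{1-m}=(-1)^{n+1}\log\tau_{m}.
$$

Let $n=3$. Then $\tau_{0}=\tau_{1}$, and $b(t)$ cancels in the ratio $\tau_{m}/\tau_{1}$. If $A=0$, then $G_{m}=0$ and $\kappa(\xi_{m})=-\nu^{2}K^{2}\cdot D/24$. Since $\nu^{2}-\frac14=m(m-1)$, Theorem~\ref{thm:C} follows.

Let $n=2$. Then $\Sigma$ is finite, and $L$ is numerically trivial on every divisor lying over $\Sigma$. This applies to $A$ by \eqref{eq:toroidal}. If $G$ also lies over $\Sigma$, the bracket in \eqref{eq:kappa} equals
$$
\frac16G^{3}+\frac1{48}G\cdot\bigl(\Delta(E)-K^{2}\bigr)=\frac16G^{3}+\frac1{24}G\cdot\bigl(2c_{2}(E)-A^{2}\bigr).
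$$
Hence
\begin{equation}\label{eq:surf}
\kappa(\xi)=-\frac{2m-1}{24}L\cdot D-c(G).
\end{equation}
Taking $G=G_{m}$ in \eqref{eq:surf} and using \eqref{eq:final}, we obtain Theorem~\ref{thm:A}. \qed

\subsection{Proof of Corollary~\ref{cor:B}}
Since $\ell A$ is integral, $G_{m}$ depends only on $m$ modulo $\ell$. This proves the periodicity. As $K_{X/T}$ is ample, $L\cdot D=0$ if and only if $X_{0}$ has no double curve. Since $X_{0}$ satisfies Serre's condition $S_{2}$, this happens if and only if $X_{0}$ is normal. This proves (1).

Suppose that $X_{0}$ is Gorenstein. Then $K_{X/T}$ is Cartier, $A$ is integral, and $G_{m}=A/2$ for all $m\geq1$. Since $X$ has rational singularities, the inclusion $L\subset K$ induces an isomorphism $Rf_{*}L\cong Rf_{*}K$. So Theorem~\ref{thm:Q} with $m=1$ gives $\kappa(L)=\kappa(K)$. The divisors $G$ attached to $L$ and $K$ are $-A/2$ and $A/2$, and $c(-G)=-c(G)$. By \eqref{eq:surf}, $c(A/2)=0$. This proves (2). \qed

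\subsection{Examples}

\begin{example}
Let $Y_{t}=C_{t}\times C'$, where $C_{t}$ acquires one node and $C'$ is a fixed curve of genus $g\geq2$. Then $A=0$ and $L\cdot D=2g-2$, so
$$
\kappa_{m}=-\frac{(2m-1)(g-1)}{12}=-\frac{\chi(C',K_{C'}^{m})}{12}.
$$
This agrees with Wolpert's formula and the product formula for analytic torsion.
\end{example}

\begin{example}\label{ex:wahl}
Suppose that $X_{0}$ has a single singular point, near which $X={\mathbf C}^{3}/\{\pm1\}$ and $t=xy-z^{2}$. This is the standard smoothing of the singularity $\frac14(1,1)$.

Blowing up the point gives a semi-stable model with exceptional divisor $F\cong{\mathbf P}^{2}$, and $D\subset F$ is a smooth conic. We have
$$
A=\tfrac12F,\qquad F^{3}=4,\qquad F\cdot D=-4,\qquad F\cdot c_{2}(E)=\chi_{\rm top}(F\setminus D)=1,\qquad L\cdot D=0 .
$$
Hence $c(aF)=\frac23a^{3}-\frac7{24}a$. Since $G_{m}=F/4$ for odd $m$ and $G_{m}=3F/4$ for even $m$, we obtain
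$$
\kappa_{m}=\frac{(-1)^{m-1}}{16}.
$$
In particular, $\det\square^{0,2}/\det\square^{0,0}$ grows like $|t|^{-1/8}$, up to powers of $\log|t|^{-2}$.
\end{example}

\end{document}
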